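\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{AAA}{Theorem A}
\newtheorem*{BBB}{Theorem B}
\newtheorem*{CCC}{Theorem C}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\U{\mathcal U}
\newcommand\V{\mathcal V}
\newcommand\F{\mathcal F}
\newcommand\Sg{\mathcal S}
\newcommand\eps{\varepsilon}
\newcommand\Id{\mathrm{Id}}
\newcommand\ol{\overline}
\newcommand\tU{\widetilde U}
\newcommand\tV{\widetilde V}
\newcommand\txi{\tilde\xi}
\newcommand\teta{\tilde\eta}
\newcommand\vt{\vartheta}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{The singular set of surfaces refracting parallel light}
\author{Claude}
\date{Autonomous unpublished manuscript}
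\subjclass[2020]{Primary 35J96; Secondary 78A05, 49Q22}

\begin{abstract}
We study weak solutions of the near-field refractor problem with a parallel source, without the Ma--Trudinger--Wang condition on the receiver and without convexity of the target. For a $C^2$ receiver, a $C^{1,1}$ target and positive H\"older intensities, every weak solution is $C^{2,\alpha}$ outside a closed set of locally finite $(n-\frac23)$-dimensional Minkowski content. An example shows that the exponent $n-\frac23$ is optimal for every $n\ge2$. Previously the singular set was known to have Lebesgue measure zero. The same estimate holds for optimal transport with general smooth costs.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\U\subset\R^n$, $n\ge2$, be bounded and open, and let the graph $\Gamma_u$ of $u\in C(\ol\U)$ be the interface between two media whose refractive indices have ratio $\eps=n_1/n_2\ne1$. A beam of intensity $f$ leaves $\U$ in the direction $e_{n+1}$. By Snell's law a ray crossing $\Gamma_u$ continues in a unit direction $Y$ such that $Y-\eps e_{n+1}$ is normal to $\Gamma_u$. It ends at a point $Z_u(x)$ of a receiver
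\[
\Sigma=\{Z\in\R^{n+1}:\psi(Z)=0\}.
\]

\subsection*{Problem}
{\it Given a bounded relatively open set $\V\subset\Sigma$ and an intensity $g$ on $\V$ with $\int_\U f=\int_\V g\,d\mathcal H^n$, find $u$ such that}
\begin{equation}\tag{RP}\label{RP}
\int_{Z_u^{-1}(E)}f\,dx=\int_E g\,d\mathcal H^n\qquad\text{\it for every Borel set }E\subset\V .
\end{equation}

The surfaces that send the whole beam to one point $Z=(z,Z^{n+1})$ are the graphs of
\begin{equation}\label{quadric}
Q(x,a,Z)=Z^{n+1}-a\eps-\sqrt{a^2+\frac{|x-z|^2}{\eps^2-1}},\qquad a>0 .
\end{equation}
They are hyperboloids if $\eps>1$ and ellipsoids if $\eps<1$. Weak solutions of \eqref{RP} are built as envelopes of these quadrics, and they need not be smooth. This paper determines how large their singular set can be.

\section{Main theorems}

Following Karakhanyan \cite{K}, we call $u$ \emph{admissible} if for every $x_0\in\U$ there are $a>0$ and $Z\in\ol\V$ such that $Q(\cdot,a,Z)$ equals $u$ at $x_0$ and lies above $u$ in $\U$ when $\eps>1$, below $u$ when $\eps<1$. Such a function is locally concave, respectively convex. We assume throughout the visibility condition of \cite{K},
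\begin{equation}\label{vis}
\nabla\psi(Z)\cdot(X-Z)>0\qquad\text{for }X\in\ol{\Gamma_u},\ Z\in\Sigma .
\end{equation}
It implies that a ray issued from $\ol{\Gamma_u}$ meets $\Sigma$ at most once. When $\eps<1$, and only then, we also assume that the target lies in the cone of directions that refraction can produce:
\begin{equation}\label{cone}
Z^{n+1}-X^{n+1}>\eps|Z-X|\qquad\text{for }X\in\ol{\Gamma_u},\ Z\in\ol\V .
\end{equation}
Where $u$ is differentiable, the focus of a supporting quadric is $Z_u(x)$.

A \emph{weak solution} is an admissible function satisfying \eqref{RP}. The $B$-type solutions of \cite{K} are weak solutions by definition. So are the $A$-type solutions: for them the left side of \eqref{RP} is at most the right side, and the total masses agree. The \emph{singular set} $\Sg$ consists of the points of $\U$ having no neighbourhood in which $u$ is $C^2$. It is relatively closed.

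The main result of \cite{K}, Theorem D there, says that $\Sg=\emptyset$ if $f,g$ are positive and $C^2$, the target is $R$-convex, and the smooth receiver satisfies a strict curvature inequality, which is condition A3 of Ma, Trudinger and Wang \cite{MTW}. Under conditions of this kind one now has $C^{1,\alpha}$ estimates \cite{GT,GK}, globally smooth solutions \cite{JT}, and interior $C^{2,\alpha}$ estimates for H\"older intensities \cite{R}. For boundary regularity in optimal transport under A3 see \cite{HW}. Both geometric hypotheses are restrictive. For instance, the curvature inequality fails for a horizontal flat screen \cite{K}. Without them singularities are to be expected \cite{C92,Loe}, and the best result we know is that of Jhaveri \cite{J}, which gives $|\Sg|=0$.

We drop both hypotheses and bound the dimension of $\Sg$.

\begin{AAA}
Let $\psi\in C^2$, let $\partial\V$ be of class $C^{1,1}$, and let $f\in C^\alpha(\ol\U)$, $g\in C^\alpha(\ol\V)$ be positive, $0<\alpha<1$. Let $u$ be a weak solution satisfying \eqref{vis}, and \eqref{cone} if $\eps<1$. Then $u\in C^{2,\alpha}_{\rm loc}(\U\setminus\Sg)$, and for each $\U'\Subset\U$ there is $C$ such that
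\begin{equation}\label{main}
\big|\{x\in\U':\dist(x,\Sg)<r\}\big|\le Cr^{2/3}\qquad\text{for all }r>0 .
\end{equation}
In particular $\mathcal H^{n-2/3}(\Sg\cap\U')<\infty$. If $\partial\V$ is only Lipschitz, the same holds with $\frac12$ in place of $\frac23$.
\end{AAA}

The set where $u$ is not differentiable has dimension at most $n-1$, so one might expect the exponent $1$ in \eqref{main}. In fact $\frac23$ cannot be improved.

\begin{BBB}
Let $n\ge2$ and $\eps>1$. There are a $C^2$ receiver, connected open sets $\U,\V$ with $C^2$ boundaries, a positive $f\in C^\alpha(\ol\U)$ for some $\alpha>0$, and a weak solution $u\in C^1(\ol\U)$ with $g=1$, satisfying \eqref{vis}, whose singular set is a compact subset of $\U$ of Hausdorff dimension $n-\frac23$.
\end{BBB}

Thus for surfaces in $\R^3$ the largest possible dimension of $\Sg$ is $\frac43$. We do not know whether the bound can be lowered for flat or $C^\infty$ receivers.

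The same question arises in optimal transport. There the singular set was shown to be Lebesgue null by Figalli and Kim \cite{FK} for the quadratic cost, and by De Philippis and Figalli \cite{DF} for general costs. Recently Chen, Li, Li, Liu and Wu \cite{CLLLW} proved that it has Hausdorff dimension at most $n-1$ for the quadratic cost and $C^\infty$ data. For that cost every singular point of differentiability is mapped to the boundary of the target. In Theorem B all the singular points are mapped to its interior. To our knowledge the following is the first dimension bound for general costs.

\begin{CCC}
Let $\U,\V\subset\R^n$ be bounded open sets, with $\partial\V$, $f$ and $g$ as in Theorem A. Let $c$ be smooth near $\ol\U\times\ol\V$. Suppose that on $\ol\U\times\ol\V$ we have $\det D^2_{xy}c\ne0$ and the maps $y\mapsto D_xc(x,y)$, $x\mapsto D_yc(x,y)$ are injective. Then the conclusions of Theorem A hold for the potential of the optimal map from $f$ to $g$.
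\end{CCC}

The exponent arises as follows. Outside a set of measure $C/\Lambda$, both $u$ at $x_0$ and its Legendre-like transform at $Z_u(x_0)$ are pointwise $C^{1,1}$ with constant $\Lambda$. We show that at such a point the solution is close to a quadratic polynomial, after an affine normalization, at every height $h\le c\Lambda^{-2}$. The section of height $c\Lambda^{-2}$ contains a ball of radius $c\Lambda^{-3/2}$, which gives \eqref{main}. The difficulty is that the sections are very eccentric, and could be cut by $\partial\V$, or by light coming from distant parts of $\U$, long before this height is reached. We show that such obstacles become convex in a blow-up, and we exclude them by a Liouville type lemma.

The paper is arranged as follows. Sections \ref{s-not} and \ref{s-form} contain the notation and the basic formulae. Section \ref{s-good} introduces the good points, Section \ref{s-liou} proves the Liouville type lemma, and Section \ref{s-flat} carries out the blow-up. A perturbation lemma is proved in Section \ref{s-pert}. The last three sections prove Theorems A, B and C.

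\section{Notations}\label{s-not}
\begin{tabbing}
$Y(X,Z)$\hspace{1.2cm}\= the unit vector $(Z-X)/|Z-X|$,\\
$\partial\V$\> the boundary of $\V$ relative to $\Sigma$,\\
$B_r$\> the ball of radius $r$ about the origin of $\R^n$,\\
$SL(n)$\> the real $n\times n$ matrices of determinant one,\\
$m$\> $2$ if $\partial\V$ is $C^{1,1}$, and $3$ if it is only Lipschitz,\\
$C,c$\> positive constants.
\end{tabbing}
Up to Section \ref{s-A} the solution $u$ and the set $\U'\Subset\U$ are fixed. Constants may depend on them and on the data. They never depend on the base pair or on the parameters $\Lambda,h,A$ introduced below.

\section{Main formulae}\label{s-form}

\subsection{The Legendre-like transform}
Put
\[
\F(X,Z)=\eps(Z^{n+1}-X^{n+1})-|Z-X|,
\]
so that $\nabla_X\F=Y-\eps e_{n+1}=-\nabla_Z\F$. On the graph of \eqref{quadric} we have $\F(\cdot,Z)=a(\eps^2-1)$. For $x\in\ol\U$ write $X=(x,u(x))$. The transform of \cite{K} and the associated gap are
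\[
v(Z)=\min_{x\in\ol\U}\F(X,Z),\qquad \Phi(x,Z)=\F(X,Z)-v(Z)\ge0\qquad(Z\in\Sigma).
\]
The function $v$ is semiconcave in $C^2$ charts of $\Sigma$. We call $(x,Z)\in\ol\U\times\ol\V$ a \emph{contact pair}, and its members \emph{partners}, if $\Phi(x,Z)=0$.

If $\eps>1$ then $\F$ decreases in $X^{n+1}$. If $\eps<1$ it increases in $X^{n+1}$ below $\Gamma_u$, by \eqref{cone}. In both cases, therefore, the focus of a supporting quadric at $x$ is a partner of $x$. So every $x\in\U$ has a partner, and so does every $Z\in\ol\V$ by the definition of $v$. The measure
\[
\pi=(\mathrm{id},Z_u)_\#(f\,dx)
\]
is supported on contact pairs and has marginals $f\,dx$ and $g\,d\mathcal H^n$.

\begin{lemma}\label{l-cap}
For $x\in\U$ and $Z\in\ol\V$ we have $Y^{n+1}(X,Z)>\min(\eps,1/\eps)$.
\end{lemma}
\begin{proof}
For $\eps<1$ this is \eqref{cone}. Let $\eps>1$. The claim is $\F(X,Z)>0$. Almost every $Z\in\V$ is the focus of a supporting hyperboloid, so $v\ge0$ on $\ol\V$. This says that $u\le Z^{n+1}-L|\cdot-z|$, where $L=(\eps^2-1)^{-1/2}$. Equality at $x$ would give a supergradient of length $L$. As an infimum of hyperboloids $u$ is $L$-Lipschitz, so it would be affine on a segment starting at $x$. But a strictly concave function touches $u$ from above at the midpoint of that segment.
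\end{proof}

\subsection{Coordinates adapted to a contact pair}
The coordinates below are a version of those used in optimal transport in \cite{LTW,FKM}. Fix a contact pair $(x_0,Z_0)$ with $x_0\in\ol{\U'}$, called the \emph{base pair}. Such pairs form a compact set. Put $U(x)=\Phi(x,Z_0)$, $V(Z)=\Phi(x_0,Z)$ and
\[
\Psi(X,Z)=\F(X,Z_0)+\F(X_0,Z)-\F(X,Z)-\F(X_0,Z_0).
\]
Then $U,V\ge0$ and
\begin{equation}\label{split}
\Phi(x,Z)=U(x)+V(Z)-\Psi(X,Z).
\end{equation}
Let $y$ be the orthogonal projection of $Z-Z_0$ to $T_{Z_0}\Sigma\cong\R^n$; it is a $C^2$ chart near $Z_0$. For arbitrary $X\ne Z_0$ set
\[
\Xi(X)=D_y\Psi(X,Z_0),\qquad s(X)=\F(X,Z_0)-\F(X_0,Z_0).
\]
Thus $s=U$ on $\Gamma_u$. We claim that
\begin{equation}\label{twist1}
|X-X_0|\le C\big(|\Xi(X)|+|s(X)|\big)\qquad\text{if $X\in\ol{\Gamma_u}$ or $X$ is close to $X_0$.}
\end{equation}
Indeed, $\Xi$ is the tangential part of $Y-Y_0$, where $Y=Y(X,Z_0)$ and $Y_0=Y(X_0,Z_0)$. By \eqref{vis} both vectors lie in a compact part of one open hemisphere bounded by $T_{Z_0}\Sigma$, so $|Y-Y_0|\le C|\Xi|$. Next, $\F(X,Z_0)=|Z_0-X|(\eps Y^{n+1}-1)$, and $|\eps Y_0^{n+1}-1|\ge c$ by Lemma \ref{l-cap}. Hence $|Z_0-X|$ and $|Z_0-X_0|$ differ by at most $C(|\Xi|+|s|)$, which proves \eqref{twist1}.

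Since $\partial_{n+1}s(X_0)=Y_0^{n+1}-\eps\ne0$, the quadric $\{s=0\}$ is a smooth graph $x\mapsto\widehat X(x)$ near $X_0$. By \eqref{twist1}, $\xi(x)=\Xi(\widehat X(x))$ is a smooth chart near $x_0$, and $(\xi,s)$ are smooth coordinates near $X_0$ in $\R^{n+1}$. Using these coordinates define
\[
\eta(Z)=D_\xi\Psi(X_0,Z).
\]
Then $D_y\eta(Z_0)=\Id$, so $\eta$ is a $C^2$ chart near $Z_0$. Moreover
\begin{equation}\label{twist2}
|Z-Z_0|\le C|\eta(Z)|\qquad\text{for all }Z\in\ol\V .
\end{equation}
By compactness it suffices to check that $\eta(Z)=0$ forces $Z=Z_0$. If $\eta(Z)=0$, then $Y(X_0,Z)-Y_0$ is parallel to the normal $Y_0-\eps e_{n+1}$ of the quadric. The line through $Y_0$ and $\eps e_{n+1}$ meets the spherical cap of Lemma \ref{l-cap} only at $Y_0$. So $Z$ and $Z_0$ lie on the same ray from $X_0$, and $Z=Z_0$.

Fix a small $r_0$, independent of the base pair. Call $x$ or $Z$ \emph{near} if it is within distance $r_0$ of $x_0$ or $Z_0$, and \emph{far} otherwise. Near points are identified with their coordinates. For far $x\in\ol\U$ we put $\xi(x)=\Xi(x,u(x))$.

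Near the base pair write $\Psi=\xi\cdot\eta+R(\xi,s,\eta)$. Each derivative of $R$ of order at most two in $\eta$, and of any order in $(\xi,s)$, is bounded. By construction
\begin{equation}\label{vanish}
R(\xi,s,0)=R(0,0,\eta)=0,\qquad D_\eta R(\xi,0,0)=D_\xi R(0,0,\eta)=0 .
\end{equation}

\begin{lemma}\label{l-exp}
For all $x\in\ol\U$ and $Z\in\ol\V$,
\[
|\Psi(X,Z)-\xi(x)\cdot\eta(Z)|\le C\big(|x-x_0|^2|Z-Z_0|^2+U(x)|Z-Z_0|\big).
\]
\end{lemma}
\begin{proof}
If both points are near, this is Taylor's formula with \eqref{vanish}. If only $x$ is near, then $\Psi=\xi\cdot\eta+O(|\xi|^2+U)$. If only $Z$ is near, then $\Psi=\Xi\cdot y+O(|y|^2)$ and $\eta=y+O(|y|^2)$. If both are far, the left side is bounded.
\end{proof}

Replacing $(\xi,\eta)$ by $(b\xi,\eta/b)$ with $c\le b\le C$, we arrange that the two marginals of $\pi$ have the same density $f_0$ at the origin of these charts. Both densities are $C^\alpha$ on their domains, with uniform bounds.

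\subsection{The equation on the regular set}

\begin{lemma}\label{l-sch}
$u\in C^{2,\alpha}_{\rm loc}(\U\setminus\Sg)$.
\end{lemma}
\begin{proof}
On $\U\setminus\Sg$ we have $D_x\Phi(x,Z_u(x))=0$. The mixed Hessian of $\Phi$ is invertible at a contact pair, because $\xi$ and $\eta$ are charts. So $Z_u$ is $C^1$. By \eqref{twist1}, a point where $v$ is differentiable has at most one partner in $\U$. The area formula and \eqref{RP} then show that the Jacobian of $Z_u$ is $f/g(Z_u)$. Differentiating $D_x\Phi(x,Z_u(x))=0$ gives
\[
\det\big(\pm D^2u-\mathcal A(x)\big)=\mathcal B(x)>0,\qquad \pm D^2u-\mathcal A\ge0,
\]
with $\mathcal A,\mathcal B$ locally $C^\alpha$; the explicit form is in \cite[Theorem A]{K}. As $u\in C^2$, the logarithm of this equation is concave and locally uniformly elliptic. The claim follows from the interior Schauder estimate for such equations \cite[Chapter 8]{CC}.
\end{proof}

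\section{Good pairs}\label{s-good}

\begin{definition}
Let $\Lambda\ge1$. A base pair is \emph{$\Lambda$-good} if $\dist(Z_0,\partial\V)\ge1/\Lambda$ and
\[
U(x)\le\Lambda|x-x_0|^2,\qquad V(Z)\le\Lambda|Z-Z_0|^2
\]
for all near $x$ and all near $Z\in\Sigma$.
\end{definition}

\begin{lemma}\label{l-meas}
The pair $(x_0,Z_u(x_0))$ is $\Lambda$-good for all $x_0\in\U'$ outside a set of measure $C/\Lambda$.
\end{lemma}
\begin{proof}
We may assume $\Lambda$ large. Let $\phi$ be convex, with supporting affine function $\ell$ at $x_0$. Since $\phi-\ell$ is nonnegative and subharmonic, its supremum on $B_r(x_0)$ is at most $C$ times its mean on $\partial B_{2r}(x_0)$. That mean is at most
\[
Cr^2\sup_{\rho\le2r}\rho^{-n}\Delta\phi(B_\rho(x_0)).
\]
The measure $\Delta\phi$ is locally finite. By the Hardy--Littlewood inequality, $\phi-\ell\le c\Lambda|\cdot-x_0|^2$ on a ball of fixed radius, except for $x_0$ in a set of measure $C/\Lambda$.

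Apply this to $\pm u$, and to $C|\cdot|^2-v$ in finitely many charts covering $\ol\V$. By \eqref{RP}, the preimages under $Z_u$ of the exceptional set for $v$ and of the $1/\Lambda$-neighbourhood of $\partial\V$ have measure at most $C/\Lambda$. At the remaining points $U$ and $V$ obey the required bounds up to affine functions. These affine functions vanish, because $U,V$ are nonnegative and vanish at the base pair.
\end{proof}

\begin{lemma}\label{l-coer}
At a $\Lambda$-good pair, for all $x\in\ol\U$ and $Z\in\ol\V$,
\[
|x-x_0|^2\le C\Lambda U(x),\qquad |Z-Z_0|^2\le C\Lambda V(Z).
\]
\end{lemma}
\begin{proof}
By \eqref{split}, $U(x)\ge\Xi(X)\cdot y-C\Lambda|y|^2$ for $|y|\le c$. Taking $y=c\,\Xi/\Lambda$ gives $|\Xi|^2\le C\Lambda U$. Now use \eqref{twist1} and the boundedness of $U$. Likewise Lemma \ref{l-exp} gives $V(Z)\ge\xi\cdot\eta(Z)-C\Lambda|\xi|^2$ for $|\xi|\le c$. Hence $|\eta|^2\le C\Lambda V$, and we use \eqref{twist2}.
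\end{proof}

\subsection{Rescaling}
Fix a $\Lambda$-good pair. Given a height $h\le\Lambda^{-m}$ and $A\in SL(n)$, define
\[
\xi=\sqrt h\,A\txi,\qquad \eta=\sqrt h\,A^{-T}\teta,\qquad U=h\tU,\qquad V=h\tV,\qquad \pi=f_0h^{n/2}\tilde\pi .
\]
Lemmas \ref{l-exp} and \ref{l-coer} give, for all $x\in\ol\U$ and $Z\in\ol\V$, near or far,
\begin{equation}\label{key}
\Big|\frac{\Phi}{h}-\big(\tU+\tV-\txi\cdot\teta\big)\Big|\le\tau(1+\tU)(1+\tV),\qquad \tau:=C_1\sqrt{\Lambda^mh},
\end{equation}
with a fixed $C_1\ge1$. The number $\tau$ does not depend on $A$.

\subsection{Approximate convexity}

\begin{lemma}\label{l-conv}
Let $M\ge1$ and $0<\theta<1$, and let $\tau$ be small depending on $M,\theta$. Suppose that finitely many $Z_j\in\ol\V$ and $t_j\ge0$ satisfy $\sum t_j\le1-\theta$ and $\sum t_j\tV(Z_j)\le M$. Then $\sum t_j\teta(Z_j)$ is the coordinate of a near point $Z\in\V$, and every partner $x$ of $Z$ satisfies
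\begin{equation}\label{conv}
\tV(Z)+\tfrac\theta2\,\tU(x)\le\sum t_j\tV(Z_j)+5M\tau .
\end{equation}
The same holds with source and target exchanged.
\end{lemma}
\begin{proof}
Suppose first that $Z\in\ol\V$ satisfies $\teta(Z)=\sum t_j\teta(Z_j)$ and $\tV(Z)\le M+1$. Then $|Z-Z_0|^2\le CM\Lambda h\le r_0^2/4$. For a partner $x$ of $Z$, \eqref{key} gives
\begin{align*}
\tU(x)+\tV(Z)&\le\txi(x)\cdot\teta(Z)+\tau(1+\tU(x))(M+2),\\
\txi(x)\cdot\teta(Z_j)&\le\tU(x)+\tV(Z_j)+\tau(1+\tU(x))(1+\tV(Z_j)).
\end{align*}
Multiply the second line by $t_j$, sum, and insert in the first:
\[
\theta\tU(x)+\tV(Z)\le\sum t_j\tV(Z_j)+5M\tau(1+\tU(x)).
\]
If $10M\tau\le\theta$, this yields \eqref{conv} and $\tV(Z)<M+1$.

Next we show that $Z\notin\partial\V$. Otherwise $\Lambda^{-2}\le|Z-Z_0|^2\le CM\Lambda h$, which is impossible for small $\tau$ if $m=3$. If $m=2$, the outer unit normal $\nu$ of $\partial\V$ at $Z$ in the chart $\eta$ satisfies
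\begin{equation}\label{ext}
\nu\cdot(\eta(Z')-\eta(Z))\le C|Z'-Z|^2\qquad\text{for all }Z'\in\ol\V .
\end{equation}
The near point with coordinate $c\nu/\Lambda$ lies in $\V$ and is closer to $Z_0$ than $Z$ is. Using it as $Z'$ gives
\[
\nu\cdot\eta(Z)\ge c/\Lambda-CM\Lambda h\ge c/(2\Lambda).
\]
Now use $Z'=Z_j$ in \eqref{ext}, multiply by $t_j$ and sum. By Lemma \ref{l-coer},
\[
\frac{c\theta}{2\Lambda}\le\Big(1-\sum t_j\Big)\nu\cdot\eta(Z)\le C\sum t_j|Z_j-Z|^2\le CM\Lambda h .
\]
This is false for small $\tau$.

Consider the set of $\lambda\in[0,1]$ for which $\lambda\sum t_j\teta(Z_j)$ is the coordinate of a near point of $\V$ with $\tV<M+1$. It is open and contains $0$. The above, applied to the weights $\lambda t_j$, shows that it is closed. So it contains $1$. With source and target exchanged the proof is the same, except that the second paragraph is not needed.
\end{proof}

\section{A Liouville type lemma}\label{s-liou}

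The next lemma is related to the boundary theory for convex domains, in particular to the obliqueness results of \cite{CLW,CT}. We give a direct proof.

\begin{lemma}\label{l-liou}
Let $\Omega,\Omega^*\subset\R^n$ be open convex sets containing $0$. Let $\phi,\phi^*$ be finite convex functions on them with $\phi(x)+\phi^*(y)\ge x\cdot y$. Suppose that some measure concentrated on the set where equality holds has as marginals the Lebesgue measures of $\Omega$ and $\Omega^*$. If $\Omega^*$ contains a ray of direction $e\ne0$, then $\sup_\Omega x\cdot e=\infty$.
\end{lemma}
\begin{proof}
Suppose not. Then $\lambda(x)=\sup_{x'\in\Omega}(x'-x)\cdot e$ is affine and positive on $\Omega$, with infimum zero. We reach a contradiction by proving
\begin{equation}\label{harn}
\lambda(q)\le2\cdot16^n\lambda(p)\qquad\text{for all }p,q\in\Omega .
\end{equation}
Put $w(y)=\phi^*(y)-p\cdot y+\phi(p)\ge0$. For $H>2w(0)$ let
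\[
D=\{y\in\Omega^*:w<H\},\qquad K=\Big\{z:\sup_{y\in D}z\cdot y<H-w(0)\Big\},\qquad P=\Omega\cap(p+K).
\]
These sets are convex, and $D$ is bounded because $p$ is interior to $\Omega$. For some $\sigma>0$ we have $p+(1+\sigma)(q-p)\in\Omega$, so $(1+\sigma)(q-p)\cdot y\le w(y)+C$. We may therefore fix $H$ so large that $q\in P$. The map $D\phi^*=p+Dw$ pushes the Lebesgue measure of $\Omega^*$ to that of $\Omega$.

(a) \emph{If $D\phi^*(y)\in P$, then $y\in D$.} Let $z=Dw(y)\in K$. If $y\notin D$, there is $y'\in[0,y]\cap\ol D$ with $w(y')=H$, and so $w(y')-z\cdot y'>w(0)$. This is impossible, since the convex function $w-z\cdot(\,\cdot\,)$ is minimal at $y$.

(b) \emph{$|D|\le8^n|P|$.} If $y\in\frac12D$, then $y+\frac12D\subset D$. Hence $Dw(y)\cdot y'\le2H$ for $y'\in D$, and $Dw(y)\in4K$. So $D\phi^*$ maps almost all of $\frac12D$ into $\Omega\cap(p+4K)\subset p+4(P-p)$.

(c) \emph{$\int_D\lambda(D\phi^*)\le\lambda(p)|D|$.} We have $\lambda(D\phi^*)=\lambda(p)-\partial_ew$. Since $\Omega^*+\R_+e\subset\Omega^*$, the function $w$ equals $H$ at the forward end of each chord of $D$ parallel to $e$. So $\partial_ew$ has nonnegative integral on each chord.

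On $\frac12(P+q)\subset P$ we have $\lambda\ge\lambda(q)/2$. By (a), (c) and (b),
\[
2^{-n-1}\lambda(q)|P|\le\int_P\lambda\le\int_D\lambda(D\phi^*)\le8^n\lambda(p)|P| .
\]
As $0<|P|\le|D|<\infty$, this is \eqref{harn}.
\end{proof}

\section{Flatness up to the critical height}\label{s-flat}

\begin{definition}
Let $0<\omega<1$. At a good pair, the height $h$ is \emph{$\omega$-flat} if for some $A\in SL(n)$ the following holds in the coordinates $\txi,\teta$. The ball $\ol B_9$ consists of near points of $\U$, respectively of $\V$. On it $\tU$ and $\tV$ differ from $\frac12|\cdot|^2$ by at most $\omega$. Whenever one member of a contact pair lies in this ball, the other is near and $|\txi-\teta|\le1$.
\end{definition}

\begin{lemma}\label{l-blow}
For every $C_0\ge1$ and $\omega$ there is $\tau_1>0$ with the following property. Suppose that $\tau\le\tau_1$ and that, for some $A$, the ball $\ol B_1$ consists of near points of $\U$, respectively of $\V$, at which $\tU,\tV\le C_0$. Then $h$ is $\omega$-flat.
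\end{lemma}
\begin{proof}
Take a sequence of counterexamples with $\tau_k\to0$. The base pair, $\Lambda$, $h$ and $A$ may all depend on $k$. In this proof constants may depend on $C_0$. Lemma \ref{l-coer} gives
\begin{equation}\label{axes}
\|A\|+\|A^{-1}\|\le C\sqrt\Lambda .
\end{equation}
As $\Lambda h\to0$, any bounded set of coordinates eventually consists of near points. Testing \eqref{key} with the points of $\ol B_1$ gives
\begin{equation}\label{lin}
|\txi|\le C(1+\tU)\ \text{ on }\ol\U,\qquad |\teta|\le C(1+\tV)\ \text{ on }\ol\V .
\end{equation}

\emph{Step 1. The limit functions.} Let $U_k,V_k$ be the functions $\tU,\tV$ on the coordinates of the near points of $\U$ and $\ol\V$, extended to $\R^n$ by $+\infty$. Along a subsequence they epi-converge to lower semicontinuous functions $\phi,\phi^*\ge0$ \cite[Chapter 7]{RW}. This means that $\liminf U_k(x_k)\ge\phi(x)$ whenever $x_k\to x$, with $U_k(x_k)\to\phi(x)$ for some such sequence, called a recovery sequence; and likewise for $V_k$.

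Apply Lemma \ref{l-conv} to recovery sequences and then let $\theta\to0$. This shows that $\phi,\phi^*$ are convex. By \eqref{key}, $\phi(x)+\phi^*(y)\ge x\cdot y$. Let $\Omega,\Omega^*\supset B_1$ be the interiors of the sets where $\phi,\phi^*$ are finite.

Let $y_k\to y\in\Omega^*$. Choose a small $\theta$ and a small simplex in $\Omega^*$ with $y/(1-\theta)$ in its interior. Apply Lemma \ref{l-conv} to recovery sequences for the vertices. For large $k$, $y_k$ represents a point of $\V$, and $\tU$ is bounded at its partners. Also $\limsup V_k(y_k)$ is at most the maximum of $\phi^*$ at the vertices. Shrinking the simplex and $\theta$, we get $V_k(y_k)\to\phi^*(y)$.

Thus each compact subset of $\Omega^*$ eventually lies in the target, and $V_k\to\phi^*$ uniformly on it. The partners of its points have bounded $\tU$, so they are near and, by \eqref{lin}, have bounded coordinates. The same is true for $\Omega$.

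\emph{Step 2. The limit measure.} Let $\pi_k$ be the restriction of $\tilde\pi$ to $\{\tU,\tV\le\tau_k^{-1/3}\}$. On this set $|x-x_0|+|Z-Z_0|\to0$ uniformly, by Lemma \ref{l-coer}. So $\pi_k$ may be regarded as a measure on $\R^n\times\R^n$ whose marginal densities are at most $1+o(1)$. On its support $U_k+V_k\le x\cdot y+o(1)$, by \eqref{key}. A subsequence therefore converges vaguely to a measure supported in $\{\phi(x)+\phi^*(y)=x\cdot y\}$, with marginal densities at most $1$. By Step 1 no mass over a compact subset of $\Omega$ or $\Omega^*$ is removed or escapes to infinity. Boundaries of convex sets are null, so the marginals are the Lebesgue measures of $\Omega$ and $\Omega^*$.

\emph{Step 3. $\Omega=\R^n$.} Otherwise take $\bar x\notin\ol\Omega$, so that $U_k(\bar x)\to\infty$. Choose $x_k\in[0,\bar x]$ with $U_k(x_k)=\min\{U_k(\bar x),\tau_k^{-1/2}\}$. Let $Z_k$ be a partner of $x_k$, possibly far, and put $\eta_k=\teta(Z_k)$, $b_k=\tV(Z_k)$. By \eqref{key} and \eqref{lin},
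\[
U_k(x_k)+(1-o(1))b_k\le x_k\cdot\eta_k+o(1)\le C(1+b_k).
\]
Hence $b_k\to\infty$. Along a subsequence $\eta_k/b_k\to e$, and $\liminf x_k\cdot e\ge1$, so $e\ne0$.

For $x\in\Omega$, divide \eqref{key} at $(x,Z_k)$ by $b_k$ to obtain $x\cdot e\le1$. On the other hand, Lemma \ref{l-conv} with the single point $Z_k$ and the weight $t/b_k$ gives $\phi^*(te)\le t$ for all $t>0$. So $\Omega^*$ contains the ray $\R_+e$. This contradicts Lemma \ref{l-liou}.

\emph{Step 4. Conclusion.} As $\Omega^*$ is convex and contains $D\phi$ almost everywhere, $\partial\phi(\R^n)\subset\ol{\Omega^*}$. Almost every $y\in\Omega^*$ is a subgradient of $\phi$ at exactly one point. As in \cite{C92}, Step 2 then gives $|\partial\phi(E)|=|E|$ for every Borel set $E$. By the J\"orgens--Calabi--Pogorelov theorem, an entire convex Aleksandrov solution of $\det D^2\phi=1$ is a quadratic polynomial \cite[Chapter 4]{F}. Since $\phi\ge0=\phi(0)$, we have $\phi=\frac12Nx\cdot x$ with $N>0$ and $\det N=1$. It follows that $\Omega^*=\R^n$ and $\phi^*=\frac12N^{-1}y\cdot y$.

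Replace $A$ by $AN^{-1/2}$. Both limits become $\frac12|\cdot|^2$. By Step 1 and \eqref{key}, contact pairs with one member in $\ol B_9$ accumulate only on the diagonal. So $h$ is $\omega$-flat for large $k$, a contradiction.
\end{proof}

\begin{proposition}\label{p-flat}
For every $\omega$ there is $\tau_2>0$ such that, at every $\Lambda$-good pair, all heights with $\tau\le\tau_2$ are $\omega$-flat. The corresponding matrices satisfy \eqref{axes}.
\end{proposition}
\begin{proof}
Fix the pair. Lemma \ref{l-blow} with $A=\Id$ and $C_0=C\Lambda$ shows that all sufficiently small heights are $\omega$-flat. If $h$ is $\omega$-flat, then with the same $A$ the height $4h$ satisfies the bound required in that lemma with $C_0=1$. Take $\tau_2=\tau_1(1,\omega)$ and argue by induction.
\end{proof}

\section{A perturbation lemma}\label{s-pert}

We pass from flatness to regularity by Caffarelli's scheme \cite{C90}, as adapted to transport problems in \cite{DF,J}. The results of \cite{J} assume a $C^{2,\alpha}$ generating function, which a $C^2$ receiver does not provide, so we include the argument.

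\begin{lemma}\label{l-pert}
There are $\theta,\omega_0\in(0,1)$ and $C$, depending only on $n$, with the following property. Let $0<\omega,\delta\le\omega_0$. Let $W\in C(\ol B_4)$ satisfy $W\ge0=W(0)$ and $|W-\frac12|x|^2|\le\omega$. Let $\gamma$ be a measure on $\ol B_4\times\ol B_4$ whose marginal densities are at most $1+\delta$, and at least $1-\delta$ on $B_2$. Suppose that
\begin{equation}\label{supp}
W(x')\ge W(x)+y\cdot(x'-x)-\delta\qquad\text{for }(x,y)\in\spt\gamma,\ x'\in\ol B_4 .
\end{equation}
Then there is $A\in SL(n)$ with $\|A-\Id\|\le C(\omega+\delta)$ and
\[
\big|\theta^{-2}W(\theta Ax)-\tfrac12|x|^2\big|\le\tfrac12\omega+C\delta^{1/6}\qquad\text{on }\ol B_4 .
\]
\end{lemma}
\begin{proof}
Let $\ol W(x')=\sup\{W(x)+y\cdot(x'-x):(x,y)\in\spt\gamma\}$. This function is convex and $4$-Lipschitz on $\R^n$. We have $\ol W\le W+\delta$ on $\ol B_4$ and $\ol W\ge W$ on $B_2$. It also satisfies \eqref{supp}.

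Let $G=\{\ol W<\frac12\}$, and let $\phi$ be the Aleksandrov solution of $\det D^2\phi=1$ in $G$ with $\phi=\frac12$ on $\partial G$. The set $G$ lies between the balls $B_{1\pm C(\omega+\delta)}$, so comparison gives $|\phi-\frac12|x|^2|\le C(\omega+\delta)$. The function $\phi$ is smooth in $G$, with dimensional bounds in $C^4(B_{3/4})$ \cite[Chapter 3]{F}. Hence $\phi-\frac12|x|^2$ solves a linear uniformly elliptic equation there, and Schauder estimates give
\begin{equation}\label{c3}
\|\phi-\tfrac12|x|^2\|_{C^3(B_{1/2})}\le C(\omega+\delta).
\end{equation}

We claim that $|\ol W-\phi|\le C\delta^{1/3}$ in $G$. Put $\sigma=\sqrt\delta$, $\phi_\pm=\frac12+(1\pm\sigma)(\phi-\frac12)$, and
\[
O^\pm_t=\{x\in G:\pm(\phi_\pm-\ol W)>t\}.
\]
Let $t\ge\delta$ and $x\in O^+_t$, and let $\ell$ be the tangent plane of $\phi_+$ at $x$, with slope $y$. The convex set $\{\ell>\ol W\}$ contains $x$ and misses $\partial G$, so it lies in $G$. In particular $y$ is a subgradient of $\ol W$ at a point of $G$, whence $|y|<2$. If $(x',y)\in\spt\gamma$, then \eqref{supp} gives $(\ell-\ol W)(x')>t-\delta$, so $x'\in O^+_{t-\delta}$. Thus
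\[
(1-\delta)(1+\sigma)^n|O_t^+|=(1-\delta)|D\phi_+(O_t^+)|\le(1+\delta)|O^+_{t-\delta}| .
\]
Now let $x\in O^-_t$ and $(x,y)\in\spt\gamma$. The affine function $\ell=\ol W(x)-\delta+y\cdot(\cdot-x)$ lies below $\ol W$. The difference $\ell-\phi_-$ exceeds $t-\delta$ at $x$ and is nonpositive on $\partial G$. At its maximum point $x'$ we have $y=D\phi_-(x')$ and $x'\in O^-_{t-\delta}$. Thus
\[
(1-\delta)|O^-_t|\le(1+\delta)(1-\sigma)^n|O^-_{t-\delta}| .
\]
In both cases $|O^\pm_{t-\delta}|\ge(1+\sigma/2)|O^\pm_t|$.

Suppose that the maximum $b$ of $\pm(\phi_\pm-\ol W)$ exceeds $\delta$ and is attained at $x$. Then $|O^\pm_{b-\delta}|\ge c\delta^n$. For the upper sign this set contains $B_{\delta/6}(x)$, as the tangent plane shows. For the lower sign it contains $x+c\delta(G-x)$, by convexity of $\phi_-$ and the Lipschitz bound for $\ol W$. Iterating,
\[
c\delta^n(1+\sigma/2)^{b/\delta-2}\le|G|,
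\]
so $b\le C\sqrt\delta\log(1/\delta)$. This proves the claim.

Since $W\ge0=W(0)$, the claim and \eqref{c3} give $|\phi(0)|+|D\phi(0)|\le C\delta^{1/6}$. Take $A=D^2\phi(0)^{-1/2}$. The quantity to be estimated is then at most $C\theta(\omega+\delta)+C\theta^{-2}\delta^{1/6}$, and we fix $\theta$ small.
\end{proof}

\section{Proof of Theorem A}\label{s-A}

\begin{proposition}\label{p-reg}
If $(x_0,Z_0)$ is $\Lambda$-good, then $\dist(x_0,\Sg)\ge c\Lambda^{-(m+1)/2}$.
\end{proposition}
\begin{proof}
Fix a small $\omega$ and then a small $\tau\le\tau_2(\omega)$; the smallness required below does not depend on the pair or on $\Lambda$. This fixes $h=c\Lambda^{-m}$. Take $A$ from Proposition \ref{p-flat} and put
\[
\widetilde R(\txi,s,\teta)=h^{-1}R(\sqrt hA\txi,hs,\sqrt hA^{-T}\teta).
\]
On bounded sets, the derivatives of $\widetilde R$ of order at most three in $(\txi,s)$ and at most two in $\teta$ are $O(\tau)$. Indeed, by \eqref{vanish},
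\[
|D^i_\xi D^j_\eta R(\xi,0,\eta)|\le C|\xi|^{(2-i)_+}|\eta|^{2-j},
\]
so by \eqref{axes} this part of $R$ contributes $O(\Lambda^2h)$. The remainder is $sR'$ with $R'(\xi,s,0)=0$, and contributes $O(\sqrt{\Lambda h})$. Also, the marginal densities of $\tilde\pi$ are within $C\tau^\alpha$ of $1$ in $C^\alpha(\ol B_9)$.

Let $(\txi_1,\teta_1)$ be any contact pair with $|\txi_1|\le1$. On $\ol B_9$ consider
\[
W=h^{-1}\Phi(\cdot,\teta_1)=\tU+\tV(\teta_1)-\txi\cdot\teta_1-\widetilde R(\txi,\tU,\teta_1).
\]
Then $W\ge0=W(\txi_1)$ and $|W-\frac12|\txi-\teta_1|^2|\le C(\omega+\tau)$. In particular $|\txi_1-\teta_1|\le C\sqrt{\omega+\tau}$. By the implicit function theorem,
\begin{equation}\label{Theta}
\tU=\Theta(\txi,W)\qquad\text{with }\|\Theta\|_{C^3}\le C .
\end{equation}
Expand $\widetilde R(\txi,\Theta(\txi,W),\teta)$ about $(\txi_1,0,\teta_1)$. We find affine coordinates $x,y$ centred at $\txi_1,\teta_1$, with linear parts $\Id+O(\tau^\alpha)$, in which the two densities agree at the origin and
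\begin{equation}\label{cubic}
h^{-1}\Phi(x,y)=W(x)+h^{-1}\Phi(0,y)-x\cdot y+O\Big(\tau\big[(|x|^2+W)|y|+|x||y|^2\big]\Big).
\end{equation}

We iterate Lemma \ref{l-pert}. At step $k$ we substitute $(\theta^kA_kx,\theta^kA_k^{-T}y)$ for $(x,y)$, where $A_0=\Id$, $A_k\in SL(n)$ and $\|A_k-\Id\|\le\frac14$. Let $W_k=\theta^{-2k}W(\theta^kA_k\cdot)$. Let $\gamma_k$ be the rescaled measure, normalized so that the densities equal one at the origin, and restricted to $\ol B_4\times\ol B_4$. The induction hypothesis has two parts:
\begin{itemize}
\item $|W_k-\frac12|x|^2|\le\omega^{(k)}$ on $\ol B_4$;
\item every contact pair with one member in $B_2$ lies in $\ol B_4\times\ol B_4$.
\end{itemize}
By flatness it holds for $k=0$ with $\omega^{(0)}=C(\sqrt{\omega+\tau}+\tau^\alpha)$.

By \eqref{cubic} and the H\"older bound for the densities, the lemma applies at step $k$ with $\delta_k=C\tau^\alpha\theta^{k\alpha}$. It gives $A_{k+1}=A_kA$ and $\omega^{(k+1)}=\frac12\omega^{(k)}+C\delta_k^{1/6}$. Moreover \eqref{supp} holds for all contact pairs in $\ol B_4\times\ol B_4$, and the choice $x'=y$ shows that $|x-y|\le2(\omega^{(k)}+\delta_k)^{1/2}$ for them. This is less than $\theta$ if $\omega,\tau$ are small, so the second part of the hypothesis persists. The sum of all $\omega^{(k)}+\delta_k$ is as small as we wish, so the induction continues.

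For some $\beta\in(0,1)$ depending on $n,\alpha$ we have $\omega^{(k)}+\delta_k\le C\theta^{k\beta}$. Hence $A_k$ converges to some $A_\infty$ at this rate, and
\[
\big|W(x)-\tfrac12|A_\infty^{-1}x|^2\big|\le C|x|^{2+\beta}.
\]
By \eqref{Theta}, $\tU$ has a second order expansion with remainder $C|\txi-\txi_1|^{2+\beta}$ at every $\txi_1\in\ol B_1$, with uniform constants. Therefore $\tU\in C^{2,\beta}(B_1)$, and $u$ is $C^2$ on the corresponding set. By \eqref{axes} this set contains the ball about $x_0$ of radius $c\sqrt{h/\Lambda}=c\Lambda^{-(m+1)/2}$.
\end{proof}

Given a small $r$, choose $\Lambda$ with $c\Lambda^{-(m+1)/2}=r$. By Proposition \ref{p-reg} and Lemma \ref{l-meas},
\[
|\{x\in\U':\dist(x,\Sg)<r\}|\le C/\Lambda=Cr^{2/(m+1)} .
\]
The exponent is $\frac23$ for $m=2$ and $\frac12$ for $m=3$. Applied to a slightly larger set, this bounds the number of disjoint $r$-balls centred in $\Sg\cap\U'$, and hence the Hausdorff measure. With Lemma \ref{l-sch}, Theorem A is proved. \qed

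\section{Proof of Theorem B: a singular set of dimension $n-\frac23$}

A surface of revolution focuses each of its parallels to a point of the axis. We place the receiver just behind the axis, touching it on a Cantor set, and perturb the surface so that the focusing arcs end inside $\U$. The extra $\frac13$ of a dimension comes from the classical construction of a $C^3$ function with many critical values.

\subsection{Auxiliary functions}
Let $K\subset[0,1]$ be the Cantor set obtained by removing at stage $j\ge1$ the $2^{j-1}$ middle intervals of length $l_j=2^{-j}j^{-2}$. Every interval of small length $l$ contains a point at distance at least $cl/\log^2l\ge2l^2$ from $K$.

Let $[0,\rho]$ be an interval remaining at a late stage, and put $K_\rho=K\cap[0,\rho]$. We choose first $\rho$ and then a parameter $\mu>0$ small. Constants do not depend on either. Define
\[
F(t)=j^{-1}l_j^{-4}(t-b)^3(b+l_j-t)^3\quad\text{on each gap }(b,b+l_j)\subset[0,\rho],
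\]
$F=0$ on $K_\rho$, and $F=\dist(\cdot,[0,\rho])^3$ elsewhere. Then $F\in C^2$ with locally uniform bounds, and $F\ge c\dist(\cdot,K)^3$.

Let $P_0''=F$ and $P_0(0)=P_0'(0)=0$. Then $P_0'(t+l)-P_0'(t)\ge cl^8$ for small $l$. The images under $P_0'$ of distinct intervals of stage $j$ are at least $cj^{-1}l_j^3=c\,8^{-j}j^{-7}$ apart. Giving these intervals equal mass, the mass distribution principle yields
\begin{equation}\label{third}
\dim_H P_0'(K_\rho)\ge\tfrac13 .
\end{equation}

We also need a $C^3$ function $E(t,t')$, defined for small $t$ and vanishing for $t\le0$, such that
\begin{equation}\label{E}
E_{t't'}=t_+^{16}+O(F(t')^{7/6}),\qquad |E|+|E_t|+|E_{t'}|+|E_{tt}|\le Ct_+^{18},\qquad |E_{tt'}|\le Ct_+^{17}.
\end{equation}
For $l=4^{-j}$ choose increasing points $b_i$, $i\in\mathbb Z$, with $l\le b_{i+1}-b_i\le3l$ and $\dist(b_i,K)\ge2l^2$. Take the function equal to $\frac12(t'-b_i)(t'-b_{i+1})$ on $[b_i,b_{i+1}]$, and let $\phi_j$ be its mollification at scale $l^2$. The derivatives of $\phi_j$ of orders $0,1,2,3$ are $O(l^2)$, $O(l)$, $O(l^{-1})$, $O(l^{-3})$. Moreover $\phi_j''=1$ except within $l^2$ of some $b_i$, where $F\ge cl^6$. With a dyadic partition of unity $\chi_j$, supported where $t\approx2^{-j}$, put
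\[
E=t_+^{16}\sum_j\chi_j(t)\phi_j(t').
\]
Since $l\approx t^2$, we obtain \eqref{E}, and the third derivatives are $O(t_+^{10})$.

\subsection{The refractor}
Write $x=(r_1\cos\vt,r_1\sin\vt,r')$ and $r=(r_1,r')\in\R^{n-1}$. We use parameters $(\vt,p)$, with $p=(p_1,p')\in\R^{n-1}$, in the box $\mathcal B=\{|\vt|,|p_1|,|p'|\le3\rho\}$. If $n=2$, all terms involving primed variables are omitted. Set
\[
t_1=|\vt|-\rho,\qquad t_2=|p'|-\rho,\qquad d_i=(t_i)_+^{16},\qquad w=F(p_1)+d_1+d_2 .
\]
Then $w\le C\rho^2$, and $\{w=0\}=[-\rho,\rho]\times K_\rho\times\{|p'|\le\rho\}$. Define $P=P_*+\Pi$, where
\[
P_*=P_0(p_1)+\tfrac12|p'|^2,\qquad \Pi=E(t_1,p_1)+E(t_2,p_1)+k(\vt,p)\frac{(t_1)_+^{18}}{17\cdot18}.
\]
The function $k$, bounded in $C^3$, is chosen below. By \eqref{E},
\begin{equation}\label{Pi}
\Pi_{p_1p_1}=d_1+d_2+O(w^{17/16}),\qquad \Pi_{\vt\vt}=kd_1+O(w^{17/16}),
\end{equation}
and all other derivatives of $\Pi$ of order at most two, including $\Pi$ itself, are $O(w^{17/16})$. For small $\rho$ it follows that
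\begin{equation}\label{hess}
D^2_pP\ge\tfrac12\diag(w,\Id),\qquad \det D_p^2P=w\big(1+O(w^{1/16})\big).
\end{equation}

Fix $0<p_0<(\eps^2-1)^{-1/2}$ and define a surface $X(\vt,p)$ by
\[
r=e_1+\mu D_pP,\qquad u=\mu P-(p_0e_1+p)\cdot(r-e_1).
\]
By \eqref{hess} and the lower bound for the increments of $P_0'$, the map $(\vt,p)\mapsto x$ is injective with H\"older continuous inverse. Up to an affine function of $r$, $-u$ is the Legendre transform of $\mu P$ in $p$, evaluated at $r-e_1$. Hence $u\in C^1$, with
\begin{equation}\label{grad}
D_ru=-(p_0e_1+p),\qquad u_\vt=\mu\Pi_\vt .
\end{equation}

\subsection{The receiver}
Write points of $\R^{n+1}$ as $(z_1,z_2,\zeta)$, and call $\{z_1=z_2=0\}$ the axis. The ray refracted at $X(\vt,p)$ depends smoothly on $(\vt,p,\mu P,\mu DP)$. Its horizontal direction is a positive multiple of $Du$.

With $P_*$ in place of $P$, the ray meets the axis at a point $\zeta_*(p)$. For $\mu=0$ the map $\zeta_*$ is the composition of Snell's law with a central projection. So for small $\mu$ it is a $C^3$ diffeomorphism near $0$, with uniform bounds. We use $q=\zeta_*^{-1}(\zeta)$ in place of $\zeta$, and let $\Sigma$ be the zero set of
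\[
\psi=z_1+\lambda(q),\qquad \lambda(q)=\mu\big(F(q_1)+(|q'|-\rho)_+^{16}\big),
\]
with $\lambda$ cut off outside a fixed neighbourhood of $q=0$. Then $\psi\in C^2$, and \eqref{vis} holds for small $\mu$.

Regard $\lambda$ for a moment as a small free parameter. The ray meets the hyperplane $z_1=-\lambda$ at a point $(z_2,q)$ that is a $C^3$ function of $(\vt,p,\mu\Pi,\mu D\Pi,\lambda)$. We have $q=p$ when the last three arguments vanish. The signed distance of this point from the meridian hyperplane $z_2=z_1\tan\vt$ is a positive multiple of $u_\vt$. Therefore
\begin{equation}\label{z2}
z_2=-\lambda\tan\vt+\mu a\,\Pi_\vt,
\end{equation}
where $a>0$ is a smooth function of $(\vt,p,\mu P,\mu DP,\lambda)$. Let $a_*(\vt,p)$ be its value for $P=P_*$ and $\lambda=0$, and choose
\[
k=-\frac1{a_*\cos^2\vt}.
\]
This is $C^3$ because $P_*$ is $C^4$.

Now put $\lambda=\lambda(q)$. By the implicit function theorem, $(\vt,p)\mapsto(\vt,q)$ is $O(\mu)$-close to the identity in $C^2$, and $|q-p|\le C\mu w$. The gradient of the nonnegative $C^2$ function $\lambda/\mu$ is bounded by a multiple of its square root, so $\lambda(q)/\mu=F(p_1)+d_2+O(w^{3/2})$. Differentiate \eqref{z2} in $\vt$ at fixed $q$. By \eqref{Pi} and the choice of $k$,
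\begin{equation}\label{J}
J:=-\mu^{-1}\cos^2\vt\ \partial_\vt z_2=w\big(1+O(w^{1/16})\big).
\end{equation}
From now on we regard $X$ and the end point $Z\in\Sigma$ of its ray as $C^2$ functions of $(\vt,q)$ in the box $\mathcal B'=\{|\vt|,|q_1|,|q'|\le2\rho\}$.

\subsection{Admissibility}
Let $X$ have parameters $(\vt,\bar q)$, and let $(X',Z')$ have parameters $(\vt',q)$. We must show that $\F(X,Z')\ge\F(X',Z')$. This says that the hyperboloid with focus $Z'$ through $X'$ lies above the surface. Let $(X_0,Z_0)$ have parameters $(\vt,q)$. Then
\begin{equation}\label{three}
\F(X,Z')-\F(X',Z')\ge I_1+I_2-C|X-X_0||Z'-Z_0|,
\end{equation}
where $I_1=\F(X,Z_0)-\F(X_0,Z_0)$ and $I_2=\F(X_0,Z')-\F(X',Z')$.

The points $X$ and $X_0$ lie in the same meridian. Let $r^0,p^0$ belong to $X_0$, and test the Legendre transform at $r$ with the slope $p^0+c(r-r^0)/\mu$. This slope is allowed in $\mathcal B$, since $|r-r^0|\le C\mu\rho$. As $D^2_p(\mu P)\le C\mu$, the point $X$ lies below the tangent plane at $X_0$ by at least $c|r-r^0|^2/\mu$. By Snell's law the level set of $\F(\cdot,Z_0)$ through $X_0$ has the same tangent plane, and $\partial\F/\partial X^{n+1}\le1-\eps<0$. Hence $I_1\ge c|X-X_0|^2/\mu$ for small $\mu$.

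For $I_2$, fix $q$ and let the angle $\sigma$ run from $\vt$ to $\vt'$. Only the coordinate $z_2$ of $Z(\sigma)$ changes. By Snell's law again,
\[
\frac d{d\sigma}\big[\F(X_0,Z(\sigma))-\F(X(\sigma),Z(\sigma))\big]
=\big[\F_{z_2}(X_0,Z(\sigma))-\F_{z_2}(X(\sigma),Z(\sigma))\big]z_2'(\sigma).
\]
Here $\F_{z_2}(X,Z)=(X^2-z_2)/|Z-X|$. The curve $X(\sigma)$ is $O(\mu)$-close in $C^1$ to the circle $(\cos\sigma,\sin\sigma,0)$, and $Z(\sigma)$ is within $O(\mu)$ of the axis. So the bracket on the right has the sign of $\vt-\sigma$ and modulus at least $c|\vt-\sigma|$. By \eqref{J}, $-C\mu\le z_2'\le0$, and thus $|\vt-\sigma|\ge c|z_2(\sigma)-z_2(\vt)|/\mu$. Integrating gives $I_2\ge c|Z'-Z_0|^2/\mu$.

For small $\mu$ the right side of \eqref{three} is therefore nonnegative.

\subsection{The domains, the intensities and the singular set}
Let $D\subset\mathcal B'$ be a smooth convex open set containing $\{w=0\}$. Let $\U$ and $\V$ be its images under $x$ and $Z$. By \eqref{hess} and \eqref{J}, both maps are local $C^2$ diffeomorphisms where $w>0$, in particular near $\partial D$. The first map is injective. The second is injective except that it collapses to a point each segment $[-\rho,\rho]\times\{q\}$ contained in $\{w=0\}$. So $\U$ and $\V$ are connected open sets with $C^2$ boundaries. Both images of $\{w=0\}$ are null sets.

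Let $g=1$, and let $f$ be the Jacobian of $Z$ divided by that of $x$. By the area formula $u$ satisfies \eqref{RP}. The function $f$ is a positive $C^1$ function of the parameters times
\[
\frac{J}{\det D^2_pP}=1+O(w^{1/16}),
\]
where the quotient is defined to be $1$ on $\{w=0\}$. Its numerator and denominator are $C^1$, so its gradient is $O(1/w)$. Take two parameter points at a small distance $l$. If $w\ge\sqrt l$ on the segment joining them, the values of the quotient differ by $O(\sqrt l)$. Otherwise $w=O(\sqrt l)$ at both points, and they differ by $O(l^{1/32})$. So $f$ is positive and H\"older continuous in the parameters, and hence in $x$.

By \eqref{grad}, $u$ is $C^2$ where $w>0$. Where $w=0$ we have $\partial r/\partial p_1=0$ but $\partial(D_ru)/\partial p_1=-e_1$, so $u$ is not $C^2$ in any neighbourhood. In cylindrical coordinates, therefore,
\[
\Sg=\{|\vt|\le\rho\}\times\big(1+\mu P_0'(K_\rho)\big)\times\{|r'|\le\mu\rho\}.
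\]
By \eqref{third} its dimension is at least $n-\frac23$. Theorem A gives equality. \qed

\section{Proof of Theorem C}

Let $\Sigma$ be a neighbourhood of $\ol\V$ in $\R^n$, and put $\F((x,t),y)=t+c(x,y)$. The potential $u$ is a maximum of functions $\mathrm{const}-c(\cdot,y)$ with $y\in\ol\V$. So it is locally semiconvex and every point has a partner. The optimal plan is supported on contact pairs.

We have $\partial_t\F=1$ and $\Xi(X)=D_yc(x_0,y_0)-D_yc(x,y_0)$. The vector $\eta(y)$ is the image of $D_xc(x_0,y_0)-D_xc(x_0,y)$ under a uniformly invertible linear map. Hence \eqref{twist1} and \eqref{twist2} follow from the hypotheses on $c$ by compactness.

Apart from the smoothness of $\F$, these are the only properties of the refractor problem used from Lemma \ref{l-exp} to the end of Section \ref{s-A}. In Lemma \ref{l-meas} one takes $u+C|x|^2$ in place of $\pm u$. The proof of Theorem A therefore applies. \qed

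\end{document}
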